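\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{remark*}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\OO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\bb}{\mathbf b}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Ch}{\mathrm{Ch}}
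\newcommand{\num}{\mathrm{num}}
\newcommand{\iso}{\mathrm{iso}}
\newcommand{\td}{\mathrm{td}}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\title{Isotropic algebraic cobordism over flexible fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the isotropic algebraic cobordism of smooth projective varieties over a flexible field of arbitrary characteristic, in all bidegrees. For every nonzero invariant ideal $J$ of the Lazard ring, the $J$-isotropic theory is concentrated in bidegrees $(2r,r)$, where it is cobordism modulo numerical equivalence with values in $\LL/J$.

This determines isotropic motivic cohomology and the completed isotropic stable stems at every prime. It also proves Vishik's isotropy conjecture in positive characteristic, including at the characteristic itself.

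The proof replaces cobordism classes by morphisms to an affine quadric and pulls back a generic linear subspace. It uses neither resolution of singularities nor norm varieties.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Categories of motives are usually studied through functors to simpler categories, and Vishik's isotropic realizations \cite{Vis22} form a large family of such functors. One fixes a prime $p$ and passes to a \emph{flexible} field, that is, a field of the form $k_0(t_1,t_2,\dots)$. One then kills the varieties all of whose closed points have degree divisible by $p$. Vishik conjectured that what remains of the mod $p$ Chow groups is their quotient by numerical equivalence \cite[Conjecture 4.7]{Vis22}. He proved this in characteristic zero \cite{Vis24}, and the result has supplied many points of the Balmer spectra of motives and of motivic spectra \cite{Vis24,DV}.

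Chow groups occupy a single line of bidegrees, and much less is known off this line. For $p=2$, Vishik computed the isotropic motivic cohomology of a point \cite[Theorem 3.7]{Vis22}. From this Tanania deduced the isotropic stable stems and the structure of cellular isotropic spectra \cite{Tan21,Tan23}. Vishik's calculation depends on Pfister quadrics, and the odd-primary case has been left open; compare \cite[Remark 4.2]{Tan24}. The proof of the conjecture has a different limitation, since it depends on resolution of singularities. In this article we treat all bidegrees, all primes and all characteristics by one argument.

The answer is simplest for algebraic cobordism. Write $\Omega^r(X)=\MGL^{2r,r}(X)$, and let $J$ be a nonzero homogeneous ideal of the Lazard ring $\LL$ which is invariant under the Landweber--Novikov operations. A smooth projective variety $X$ has a degree map $\deg\colon\Omega^*(X)\to\LL$. We call $X$ \emph{anisotropic} if this map lands in $J$. We write $\Omega^*_{\num}(X)$ for the quotient of $\Omega^*(X)$ by the kernel of the pairing $(x,y)\mapsto\deg(xy)\in\LL/J$. Killing the anisotropic varieties is a smashing localization of $\SH(k)$. We denote its unit by $\one_J$ and put $\MGL_J=\MGL\otimes\one_J$.

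\begin{remark*}
The image of $\deg$ is always an invariant ideal, so nothing is gained by allowing other ideals $J$ in the definition of anisotropy. For quotients by non-invariant ideals, isotropic and numerical equivalence can differ. Vishik has shown this for $\CH^*/4$ \cite[Theorem 2.2]{Vis26}.
\end{remark*}

\begin{theorem*}
Let $k$ be a flexible field of any characteristic, $J\subset\LL$ a nonzero invariant ideal, and $X$ a smooth projective variety over $k$. Then
\[
\MGL_J^{a,b}(X)\cong
\begin{cases}
\Omega^b_{\num}(X)&\text{if }a=2b,\\
0&\text{otherwise.}
\end{cases}
\]
\end{theorem*}

In particular $\pi_{**}\MGL_J=\LL/J$. The original isotropic category corresponds to the ideal $J=I(p)$ of classes whose Chern numbers are all divisible by $p$. In this case we deduce that isotropic motivic cohomology is
\[
H^{**}_{\iso}(X,\F_p)\cong\Ch^*_{\num}(X)\otimes\Lambda_{\F_p}(r_0,r_1,r_2,\dots)
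\]
for every prime $p$, including $p=\operatorname{char}k$. The part in bidegrees $(2r,r)$ is the isotropy conjecture. For general $J$, the $\MGL_J$-modules generated by smooth projective varieties form the category of bounded complexes of numerical motives. The homotopy groups of the $\MGL$-completion of $\one_J$ are the groups $\Ext_{\MU_*\MU}(\MU_*,\MU_*/J)$.

The proof works with open subsets $W$ of smooth projective varieties on which the degree is still defined modulo $J$. We call these \emph{large}. Over a flexible field they are isotropically equivalent to their compactifications, and they can be shrunk to become affine. On an affine variety, a motivic map to a sphere $S^{2m,m}$ is an actual morphism to the quadric $Q_{2m}$. This quadric carries a family of linear subspaces whose total space is an affine bundle over an open subset of $Q_{2m}$. Consequently all cobordism classes on the preimage of the generic subspace come from $W$. If the class of the preimage is numerically trivial, then its complement is again large, and the class vanishes there.

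Two further steps lead from this observation to the theorem. First, Atiyah duality on a Grassmannian converts an arbitrary cobordism class into a map to a sphere. Second, we run the argument in families indexed by a finite simplicial complex, and this reaches the remaining bidegrees. In positive characteristic we rely on the integral Hopkins--Morel isomorphism, recently proved by Bachmann and Hopkins \cite{BH}.

\begin{remark*}
For $\operatorname{char}k=0$ and $a=2b$, the theorem is essentially the main result of \cite{Vis24}, which is stated there for invariant quotients of $\mathrm{BP}$. We take two ideas from that paper. One is Lemma \ref{lem:operations}, and the other is the use of a Grassmannian to turn Landweber--Novikov operations into intersection numbers. Controlling the cycles on a generic hypersurface by means of the incidence variety is an older technique; see \cite{CTL} and \cite[\S3]{Vis22}.
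\end{remark*}

\subsection{Organization}
Section 2 collects what we need about cobordism, the isotropic sphere and affine quadrics. Section 3 studies large open subsets and proves a vanishing theorem for them. Section 4 deduces the main theorem and its consequences.

\subsection{Notation and conventions}
\begin{itemize}
\item Outside \S\ref{ss:cobordism} we fix a flexible field $k=k_0(t_1,t_2,\dots)$ and a nonzero invariant ideal $J\subset\LL$. We put $k_n=k_0(t_1,\dots,t_n)$.
\item A \emph{variety} is a smooth quasi-projective scheme over a field. It may be empty or disconnected, and shifts by a dimension are understood componentwise.
\item We write $\otimes$ for the tensor product in $\SH(k)$, $\one$ for its unit, and $T=S^{2,1}$. Colimits of motivic spaces are homotopy colimits. A simplicial complex is viewed as a constant motivic space.
\item A class in $E^{a,b}(Y)$ has \emph{Chow degree} $2b-a$. We put $\Omega^r(Y)=\MGL^{2r,r}(Y)$ for every motivic space $Y$.
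\item The Lazard ring is $\LL=\Z[a_1,a_2,\dots]$, with $a_i\in\LL^{-i}$. As in \cite[\S6]{Hoy}, we choose the generators so that $I(p)=(p,a_{p-1},a_{p^2-1},\dots)$ for every prime $p$.
\item $\Ch^*_{\num}(X)$ is the quotient of $\CH^*(X)/p$ by the kernel of the $\F_p$-valued intersection pairing.
\end{itemize}

\section{Preliminaries}

\subsection{Algebraic cobordism}\label{ss:cobordism}
In this subsection the base field is arbitrary. We use the standard formalism of oriented theories: projective pushforward, the projection formula, transversal base change, the Gysin sequence and the projective bundle formula \cite{Deg}. We also use that $\MGL$-cohomology takes cofiltered limits of varieties with affine transition maps to colimits.

If $F$ is a projective variety and $\xi\in K_0(F)$, then the Thom spectrum $\Th_F(\xi)$ is dualizable, with dual $\Th_F(-T_F-\xi)$ \cite{Rio}. Cap product with the fundamental class $[F]$ is therefore an isomorphism $\Omega^*(F)\cong\MGL_{2*,*}(F)$. Pushforward along $q\colon Y\times F\to Y$ is slant product with $[F]$ \cite[\S5]{Deg}. In this form, $q_*$ is defined for every motivic space $Y$ and for cohomology with coefficients in any $\MGL$-module, and it is natural in both.

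\begin{theorem}[Hopkins--Morel, Hoyois \cite{Hoy}, Bachmann--Hopkins {\cite[\S1.2]{BH}}]\label{thm:HM}
Over every field, the canonical map $\MGL/(a_1,a_2,\dots)\to H\Z$ is an equivalence.
\end{theorem}

\begin{corollary}\label{cor:basic}
Let $X$ be a variety over a field $\kappa$.
\begin{enumerate}
\item $\MGL^{a,b}(X)=0$ for $a>2b$, and $\Omega^r(X)=0$ for $r>\dim X$.
\item $\Omega^*(\Spec\kappa)=\LL$ and $\Omega^*(X)\otimes_\LL\Z=\CH^*(X)$.
\item For $U\subset X$ open, $\Omega^*(X)\to\Omega^*(U)$ is surjective.
\item If $\kappa$ is infinite and $\kappa'/\kappa$ is purely transcendental, then $\Omega^*(X)\cong\Omega^*(X_{\kappa'})$.
\end{enumerate}
\end{corollary}
\begin{proof}
Theorem \ref{thm:HM} identifies the slices of $\MGL$ \cite{Spi}. As in \cite[\S8]{Hoy}, it gives a strongly convergent spectral sequence of $\LL$-modules
\[
H^{a+2n,b+n}(X,\Z)\otimes\LL^{-n}\Longrightarrow\MGL^{a,b}(X).
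\]
The terms vanish if $a>2b$ or $a+n>b+\dim X$, which gives (1). The terms with $a=2b$ form $\CH^*(X)\otimes\LL$ and are permanent cycles. This gives (2), since Chern numbers show that $\LL\to\Omega^*(\Spec\kappa)$ is injective. The map in (3) is surjective modulo $\LL^{<0}$ by (2), and hence surjective by descending induction on the degree.

For (4) we may assume that $\kappa'=\kappa(\A^N)$. Then $\Omega^*(X_{\kappa'})$ is the colimit of $\Omega^*(X\times B)$ over the nonempty affine open subsets $B\subset\A^N$. Each map $\Omega^*(X)\to\Omega^*(X\times B)$ is surjective by homotopy invariance and (3). It is injective because $B$ has a rational point.
\end{proof}

There is an equivalence $\MGL\otimes\MGL\simeq\MGL[\bb]$, where $\bb=(b_1,b_2,\dots)$ \cite[\S6]{NSO}. It gives the total Landweber--Novikov operation, a natural ring homomorphism
\[
S\colon\Omega^*(X)\to\Omega^*(X)[\bb],\qquad S(x)=\sum_\alpha s_\alpha(x)\bb^\alpha.
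\]
Here $s_0$ is the identity and the other $s_\alpha$ raise the degree. By a \emph{stable operation} we mean a map $\MGL\to\Sigma_T^j\MGL$. Each one is a possibly infinite $\LL$-linear combination of the $s_\alpha$. A homogeneous ideal $J\subset\LL$ is \emph{invariant} if $S(J)\subset J[\bb]$.

We extend $S$ to a $\Z[\bb]$-linear endomorphism of $\Omega^*(X)[\bb]$. By Corollary \ref{cor:basic}(1), $S-\mathrm{id}$ is locally nilpotent, so $S$ is an automorphism. For projective $X$, the Riemann--Roch theorem \cite[Theorem 2.5.4]{Pan} provides a unit $\td_X\in\Omega^*(X)[\bb]$ such that
\begin{equation}\label{eq:RR}
S(\deg x)=\deg(S(x)\,\td_X).
\end{equation}

\subsection{Numerical triviality}
Let $X$ be a projective variety. A class $x\in\Omega^*(X)$ is \emph{numerically trivial} if $\deg(xy)\in J$ for all $y\in\Omega^*(X)$. These classes form an ideal containing $J\Omega^*(X)$. By the projection formula, they are preserved by pullback and pushforward between projective varieties. The variety $X$ is anisotropic exactly when all its classes are numerically trivial.

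\begin{lemma}[Vishik {\cite[\S4]{Vis24}}]\label{lem:operations}
Stable operations preserve numerical triviality.
\end{lemma}
\begin{proof}
Let $x$ be numerically trivial and $y\in\Omega^*(X)$. Write $y=S(y')\td_X$ with $y'\in\Omega^*(X)[\bb]$. Then \eqref{eq:RR} gives $\deg(S(x)y)=S(\deg(xy'))\in J[\bb]$. So each $s_\alpha(x)$ is numerically trivial, and only finitely many of them are nonzero.
\end{proof}

\begin{lemma}\label{lem:powers}
Let $\mathcal L$ be a line bundle on a projective variety. Then $c_1(\mathcal L^{\otimes e})$ is numerically trivial for all sufficiently divisible $e$.
\end{lemma}
\begin{proof}
A nonzero homogeneous element of $J$ has a nonzero Chern number, and this number lies in $J$ by invariance. So $J$ contains an integer $n>0$. The $n$-series of the formal group law satisfies $[n](t)\in(n,t^2)$, and hence $[n^j](t)\in(n,t^{2^j})$. Since $c_1(\mathcal L)$ is nilpotent, $c_1(\mathcal L^{\otimes e})$ is divisible by $n$ whenever $e$ is divisible by a large power of $n$.
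\end{proof}

\subsection{The isotropic sphere}\label{ss:sphere}
Let $\mathbf A$ be the disjoint union of a set of representatives of the anisotropic projective varieties over $k$. Let $\check C(\mathbf A)$ be the colimit of its \v Cech nerve. Following \cite{Vis22,Tan21}, we put
\[
\one_J=\cofib\bigl(\Sigma^\infty_+\check C(\mathbf A)\to\one\bigr).
\]
A \v Cech nerve becomes contractible over any base on which it has a section. So $\one_J$ pulls back to zero on every $k$-scheme which maps to an anisotropic projective variety $A$. In particular $\one_J\otimes\Sigma^\infty_+A=0$. Thus $\one_J$ is an idempotent algebra, and tensoring with it is the localization that kills the localizing tensor ideal generated by these varieties.

Put $C_A=\cofib(\Sigma^\infty_+A\to\one)$. The space $\check C(A)$ is the colimit of the iterated joins of $A$, and finite disjoint unions of anisotropic varieties are anisotropic. We therefore have an expression by filtered colimits under $\one$,
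\begin{equation}\label{eq:joins}
\one_J\simeq\colim_A\,\colim_n\,C_A^{\otimes n}.
\end{equation}

\begin{lemma}\label{lem:easy}
Let $X$ be a variety. Then $\MGL_J^{a,b}(X)=0$ for $a>2b$. The map $\Omega^*(X)\to\MGL_J^{2*,*}(X)$ is surjective, and its kernel consists of the pushforwards from $X\times A$, for $A$ projective and anisotropic.
\end{lemma}
\begin{proof}
Let $F$ be a projective variety of dimension $d$. By duality, the spectrum of maps from $\Sigma^\infty_+X$ to $\Sigma_T^b\MGL\otimes\Sigma^\infty_+F$ has $i$-th homotopy group $\MGL^{2(b+d)-i,b+d}(X\times F)$. It is connective by Corollary \ref{cor:basic}(1). Since $\Sigma^\infty_+X$ is compact, the spectrum of maps to $\Sigma^b_T\MGL\otimes\Sigma^\infty_+\check C(\mathbf A)$ is the realization of a simplicial connective spectrum. So it is connective, and its $\pi_0$ is a quotient of $\bigoplus_A\Omega^{b+\dim A}(X\times A)$. The cofiber sequence defining $\one_J$ now gives the claims.
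\end{proof}

\subsection{Affine quadrics}
For $m\ge1$ let
\[
Q=Q_{2m}=\Bigl\{\sum_{i=1}^m x_iy_i=z(1-z)\Bigr\}\subset\A^{2m+1}.
\]
Let $\Pi_0\subset Q$ be given by $x_1=\dots=x_m=z=0$. It is an affine space of codimension $m$ with trivial normal bundle.

\begin{theorem}\label{thm:quadric}
The following hold over any field.
\begin{enumerate}
\item The variety $Q\setminus\Pi_0$ is $\A^1$-contractible. Hence $Q\to Q/(Q\setminus\Pi_0)\simeq T^m$ is a motivic equivalence.
\item For an affine variety $W$, the simplicial set $\operatorname{Hom}(W\times\Delta^\bullet,Q)$ computes the space of maps from $W$ to $Q$ in motivic spaces.
\end{enumerate}
\end{theorem}

Part (1) is due to Asok, Doran and Fasel \cite[Theorems 2.2.5 and 3.1.1]{ADF}. Part (2) is due to Asok, Hoyois and Wendt for infinite fields of characteristic different from $2$ \cite[Theorem 4.2.2]{AHW}, and is \cite[Theorem 2]{Aso} in general.

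We write $u$ for the tautological class in $\Omega^m(T^m)$. Under the equivalence in (1) it corresponds to $[\Pi_0]\in\Omega^m(Q)$.

\section{Large open subsets}

\begin{definition}
An open subset $W$ of a projective variety $P$ is \emph{large} if every class in $\Omega^*(P)$ which vanishes on $W$ has degree in $J$.
\end{definition}

By Corollary \ref{cor:basic}(3), the degree then descends to a map $\deg_W\colon\Omega^*(W)\to\LL/J$. We call $x\in\Omega^*(W)$ numerically trivial if $\deg_W(xy)=0$ for all $y\in\Omega^*(W)$. Equivalently, some (or every) lift of $x$ to $P$ is numerically trivial. Thus Lemma \ref{lem:operations} also holds on $W$. If $A\subset P$ is a smooth closed subvariety, the Gysin sequence shows that $P\setminus A$ is large if and only if $A$ is anisotropic.

This section proves two theorems about large subsets.

\begin{theorem}\label{thm:invisible}
If $W\subset P$ is large, then $\one_J\otimes\Sigma^\infty_+W\to\one_J\otimes\Sigma^\infty_+P$ is an equivalence.
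\end{theorem}

\begin{theorem}\label{thm:vanishing}
Let $W\subset P$ be large, let $K$ be a finite simplicial complex, and let $x\in\Omega^r(W\times K)$. Suppose that for every vertex $v$ of $K$ the restriction $x_v\in\Omega^r(W)$ is numerically trivial. Then $x$ maps to zero in $\MGL_J^{2r,r}(W\times K)$.
\end{theorem}

The proofs are in \S\ref{ss:hypersurfaces} and \S\ref{ss:vanishing}. We first record two closure properties.

\begin{lemma}\label{lem:closure}
The intersection of two large subsets of $P$ is large. If $W\subset P$ and $W'\subset P'$ are large, then so is $W\times W'\subset P\times P'$.
\end{lemma}
\begin{proof}
Let $W_1,W_2\subset P$ be large, and let $x\in\Omega^*(P)$ vanish on $W_1\cap W_2$. By Mayer--Vietoris and Corollary \ref{cor:basic}(3), there is $y\in\Omega^*(P)$ which agrees with $x$ on $W_1$ and vanishes on $W_2$. Then $\deg x=\deg(x-y)+\deg y$ lies in $J$.

A class on $P\times P'$ which vanishes on $W\times P'$ pushes forward to a class on $P$ which vanishes on $W$. So $W\times P'$ is large. The same holds for $P\times W'$, and we intersect the two.
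\end{proof}

\subsection{Generic fibers}
We say that a property holds for \emph{generic} $\eta\in\A^N(k)$ if it holds for $\eta=(t_{n+1},\dots,t_{n+N})$ for all sufficiently large $n$. Finitely many such properties can be imposed at once. Lying in a given nonempty open subset of $\A^N_k$ is such a property, because the subset is defined over some $k_n$. Flexibility enters the proof only through this notion.

\begin{proposition}\label{prop:generic}
Let $W\subset P$ be large and let $\mathcal Z\subset W\times\A^N$ be a closed subscheme. Suppose that
\begin{enumerate}
\item the projection makes $\mathcal Z$ a torsor under a vector bundle over an open subset of $W$, and
\item the class $[\mathcal Z]\in\Omega^*(W\times\A^N)=\Omega^*(W)$ is numerically trivial.
\end{enumerate}
Then $W\setminus\mathcal Z_\eta$ is large for generic $\eta\in\A^N(k)$.
\end{proposition}
\begin{proof}
Take $n\ge1$ so large that all the data are defined over $k_n$. By Corollary \ref{cor:basic}(4), largeness and numerical triviality are unaffected by the extensions $k_n\subset k_{n+N}\subset k$. We may therefore regard $P$, $W$ and $\mathcal Z$ as varieties over $k_n$, and prove the conclusion over $k'=k_{n+N}$. This is the function field of $\A^N$ over $k_n$, and $\mathcal Z_\eta$ is the generic fiber of $\mathcal Z\to\A^N$.

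Let $x\in\Omega^*(P)=\Omega^*(P_{k'})$ vanish on $W_{k'}\setminus\mathcal Z_\eta$. By continuity, it vanishes on $(W\times B)\setminus\mathcal Z$ for some nonempty open $B\subset\A^N$. Let $i\colon\mathcal Z_B\to W\times B$ be the inclusion. By (1), $\mathcal Z_B$ is smooth, so the Gysin sequence gives $x|_{W\times B}=i_*y$ for some $y\in\Omega^*(\mathcal Z_B)$.

The map $\mathcal Z_B\to W$ is a composite of open immersions and a vector bundle torsor. Hence $\Omega^*(W)\to\Omega^*(\mathcal Z_B)$ is surjective, and $y$ is the pullback of some $a\in\Omega^*(W)$. The projection formula gives $x|_{W\times B}=a\cdot[\mathcal Z]$. Restricting to a rational point of $B$, we get $x|_W=a\cdot[\mathcal Z]$ in $\Omega^*(W)$. By (2), $\deg x\in J$.
\end{proof}

\begin{corollary}\label{cor:section}
Let $W\subset P$ be large, and let $\mathcal L$ be a line bundle on $P$ with $c_1(\mathcal L)$ numerically trivial. Let $s_1,\dots,s_N$ be sections of $\mathcal L$ without common zero on $W$. Then $W\setminus\{\sum\eta_is_i=0\}$ is large for generic $\eta$.
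\end{corollary}
\begin{proof}
Let $\mathcal Z$ be the total space of the kernel of $\OO_W^N\to\mathcal L|_W$. It is the zero locus of a transversal section of $\mathcal L$ on $W\times\A^N$, so its class is $c_1(\mathcal L)$. Apply Proposition \ref{prop:generic}.
\end{proof}

\subsection{Anisotropic hypersurfaces}\label{ss:hypersurfaces}

\begin{lemma}\label{lem:hull}
Let $W\subset P$ be large, and give $Z=P\setminus W$ its reduced scheme structure.
\begin{enumerate}
\item $W$ contains a large affine open subset.
\item $Z$ admits a closed immersion into an anisotropic projective variety.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Lemma \ref{lem:powers}, there is an ample line bundle $\mathcal L$ such that $c_1(\mathcal L)$ is numerically trivial and $\mathcal I_Z\otimes\mathcal L$ is globally generated. The nonvanishing locus of a generic section of $\mathcal I_Z\otimes\mathcal L$ is affine and contained in $W$. It is large by Corollary \ref{cor:section}.

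(2) Choose an embedding $i\colon P\to\PP^M$ with $M>2\dim P$. We first show that $\PP^M\setminus Z$ is large. Let $x\in\Omega^*(\PP^M)$ vanish on it, and write $x=i_*y$. The Gysin sequences of the pairs $(\PP^M,P)$ and $(\PP^M\setminus Z,W)$ have the same open term $\PP^M\setminus P$. The second sequence shows that $y|_W$ is the boundary of a class $c$ on $\PP^M\setminus P$. Subtracting from $y$ the boundary of $c$ in the first sequence, we may assume that $y|_W=0$. Then $\deg x=\deg y\in J$.

Let $\mathcal I$ be the ideal sheaf of $Z$ in $\PP^M$. Choose $e$ such that $c_1(\OO(e))$ is numerically trivial and $\mathcal I(e-1)$ is globally generated. Let $A\supset Z$ be the zero locus of a generic section of $\mathcal I(e)$. Its complement is large by Corollary \ref{cor:section}, so it remains to see that $A$ is smooth.

Consider a geometric point of $\PP^M$. If it lies outside $Z$, then the sections of $\mathcal I(e)$ realize all $1$-jets there, so being singular at the point imposes $M+1$ linear conditions. If it lies in $Z$, then their differentials span a space containing the conormal space of $P$. In this case being singular imposes at least $M-\dim P>\dim Z$ conditions. So the sections with singular zero locus lie in a proper closed subset.
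\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:invisible}]
Let $\pi\colon P\to\Spec k$ be the structure map and $i\colon Z\to P$ the inclusion of the complement of $W$. By the localization theorem \cite[\S3, Theorem 2.21]{MV} and the smooth projection formula, the cofiber of our map is $\pi_\sharp i_*i^*\pi^*\one_J$. By Lemma \ref{lem:hull}(2), $Z$ maps to an anisotropic projective variety. Hence $i^*\pi^*\one_J=0$, as noted in \S\ref{ss:sphere}.
\end{proof}

\subsection{From cobordism to cohomotopy}

\begin{proposition}\label{prop:cohomotopy}
Let $Y$ be a compact motivic space and $x\in\Omega^r(Y)$. There exist a projective bundle $F$ over a Grassmannian, an integer $m\ge1$ and a map of motivic spaces $f\colon Y\times F\to T^m$ with the following properties, where $q\colon Y\times F\to Y$ is the projection.
\begin{enumerate}
\item For each homogeneous $c\in\Omega^*(F)$ there is a stable operation $\theta_c$ with $q_*(f^*u\cdot c)=\theta_c(x)$.
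\item There is $c\in\Omega^*(F)$ with $q_*(f^*u\cdot c)=x$.
\end{enumerate}
\end{proposition}
\begin{proof}
By compactness, $x$ factors as
\[
\Sigma^\infty_+Y\xrightarrow{\ \tilde x\ }\Sigma_T^rM\xrightarrow{\ \iota\ }\Sigma_T^r\MGL,
\qquad M=\Sigma_T^{-n}\Sigma^\infty\Th(\gamma).
\]
Here $\gamma\subset\OO^N$ is the tautological bundle on some Grassmannian $G=\mathrm{Gr}(n,N)$. The $\LL$-algebra $\Omega^*(G)$ is generated by the Chern classes of $\gamma$. By the Thom isomorphism, every class in $\MGL^{2*,*}(M)$ is therefore the restriction along $\iota$ of a stable operation.

Let $\delta=\OO^N/\gamma$ and $\nu=\delta\oplus(\gamma^\vee\otimes\gamma)\oplus(\delta^\vee)^{\oplus N}$. Since $T_G=\gamma^\vee\otimes\delta$, we have $\nu+T_G+\gamma=N+N^2$ in $K_0(G)$. So the dual of $M$ is $M^\vee\simeq\Sigma_T^{-l}\Sigma^\infty\Th(\nu)$ for some $l$. The map $\tilde x$ is then adjoint to a map
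\[
\Sigma^\infty(Y_+\wedge\Th(\nu))\to\Sigma_T^{r+l}\one.
\]
A stable map out of a compact pointed space exists unstably after finitely many $T$-suspensions \cite[Theorem 5.2]{Voe}. After adding trivial summands to $\nu$, which increases $l$, our map thus comes from a map $Y_+\wedge\Th(\nu)\to T^m$ with $m=r+l\ge1$. Let $F=\PP(\nu\oplus\OO)$, and define $f$ by composing with the quotient map $F_+\to\Th(\nu)$.

Consider the composite
\[
\Omega^*(F)\cong\MGL_{2*,*}(F)\to\MGL_{2*,*}(M^\vee)\cong\MGL^{2*,*}(M),\qquad c\mapsto\beta_c,
\]
where we suppress the changes of grading. It is surjective by the projective bundle formula. The class $q_*(f^*u\cdot c)$ is the slant product of $f^*u$ with $c\cap[F]$. Since $f$ was obtained from $\tilde x$ and the evaluation $M\otimes M^\vee\to\one$, this slant product is $\beta_c\circ\tilde x$. For (1), choose $\theta_c$ restricting to $\beta_c$. For (2), choose $c$ with $\beta_c=\iota$.
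\end{proof}

\subsection{A family of linear subspaces}
On $Q=Q_{2m}$ consider the column vectors
\[
\mathbf x=(x_1,\dots,x_m,z),\qquad\mathbf y=(y_1,\dots,y_m,z-1).
\]
The equation of $Q$ is $\mathbf x\cdot\mathbf y=0$. Let $\mathrm{Alt}$ be the affine space of alternating matrices of size $m+1$, and put
\[
\Pi=\{\mathbf x=B\mathbf y\}\subset Q\times\mathrm{Alt}.
\]
We write $\Pi_B\subset Q$ for the fiber over $B\in\mathrm{Alt}(k)$. For $B=0$ this is the subspace $\Pi_0$ defined earlier.

\begin{lemma}\label{lem:family}
The projection makes $\Pi$ a torsor under a vector bundle over the open subset $\{\mathbf y\ne0\}$ of $Q$. Its class in $\Omega^m(Q\times\mathrm{Alt})=\Omega^m(Q)$ is $u$. In particular, $u$ vanishes on $Q\setminus\Pi_B$ for every $B$.
\end{lemma}
\begin{proof}
At a point with $\mathbf y=0$ we have $z=1$, so $\mathbf x\ne0$ and the fiber of $\Pi$ is empty. On $\{\mathbf y\ne0\}$, the vectors orthogonal to $\mathbf y$ form a bundle $\mathbf y^\perp$ of rank $m$. The bundle map $\mathrm{Alt}\otimes\OO\to\mathbf y^\perp$, $B\mapsto B\mathbf y$, is surjective. Indeed, locally there is $\mathbf v$ with $\mathbf v\cdot\mathbf y=1$, and then $\mathbf a\in\mathbf y^\perp$ is the image of $\mathbf a\mathbf v^{t}-\mathbf v\mathbf a^{t}$.

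The scheme $\Pi$ is the preimage of the section $\mathbf x$ under this map. So it is a torsor under the kernel, and it has codimension $m$ in $Q\times\mathrm{Alt}$. Its scheme-theoretic intersection with $Q\times\{0\}$ is $\Pi_0$, which is smooth of codimension $m$ in $Q$. Transversal base change gives $[\Pi]=[\Pi_0]=u$. The last claim holds because $[\Pi]$ vanishes on the complement of $\Pi$.
\end{proof}

\begin{corollary}\label{cor:preimage}
Let $W\subset P$ be large, and let $\psi\colon W\to Q$ be a morphism of varieties such that $\psi^*u$ is numerically trivial. Then $\psi^{-1}(Q\setminus\Pi_B)$ is large for generic $B$.
\end{corollary}
\begin{proof}
Apply Proposition \ref{prop:generic} to $\mathcal Z=W\times_Q\Pi$. Condition (1) is inherited from $\Pi$. Since $\Pi\to Q$ is smooth, the pullback is transversal and $[\mathcal Z]=\psi^*u$.
\end{proof}

\subsection{Proof of the vanishing theorem}\label{ss:vanishing}

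\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
\emph{Step 1: reduction to a map to $Q$.}
Apply Proposition \ref{prop:cohomotopy} to $Y=W\times K$, and put $w=f^*u$. The subset $W\times F\subset P\times F$ is large. We claim that $w_v\in\Omega^m(W\times F)$ is numerically trivial for each vertex $v$.

Since $F$ is a projective bundle over a Grassmannian, $\Omega^*(W\times F)$ is spanned by external products $a\times c$ with $c$ homogeneous. For these we have
\[
\deg_{W\times F}\bigl(w_v\cdot(a\times c)\bigr)=\deg_W\bigl(a\cdot\theta_c(x_v)\bigr)=0
\]
by Proposition \ref{prop:cohomotopy}(1) and Lemma \ref{lem:operations}. This proves the claim.

By Proposition \ref{prop:cohomotopy}(2), it suffices to show that $w$ maps to zero in $\MGL_J$-cohomology. So we replace $(P,W,x)$ by $(P\times F,W\times F,w)$. By Lemma \ref{lem:hull}(1) and Theorem \ref{thm:invisible}, we may also shrink $W$ to a large affine subset. We are reduced to the case where $W$ is affine and $x=f^*u$ for a map of motivic spaces $f\colon W\times K\to Q$.

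\emph{Step 2: representing $f$ by morphisms.}
By Theorem \ref{thm:quadric}(2) and simplicial approximation, after subdividing $K$ and ordering its vertices we can represent $f$ by a simplicial map $K\to\operatorname{Hom}(W\times\Delta^\bullet,Q)$. Subdivision preserves the hypothesis, since $x_v$ depends only on the component of $v$.

Let $I$ be the set of vertices. For a simplex $\sigma\subset I$ of $K$, let $\Delta^\sigma\subset\A^\sigma$ be the hyperplane $\sum_{i\in\sigma}s_i=1$. We now have morphisms $\varphi_\sigma\colon W\times\Delta^\sigma\to Q$ which are compatible with inclusions of faces. The map $f$ is the induced map
\[
W\times K\simeq\colim_\sigma W\times\Delta^\sigma\to Q,
\]
where the colimit is over the poset of nonempty simplices.

\emph{Step 3: replacing the simplices by large subsets.}
Let $\PP^I$ be the projective space with homogeneous coordinates $(X_i)_{i\in I}$, and let $\PP^\sigma\subset\PP^I$ be the coordinate subspace belonging to $\sigma$. Choose $e\ge1$ such that $c_1(\OO(e))$ is numerically trivial on $\PP^I$. Put $g=\sum_i\eta_iX_i^e$ for generic $\eta\in\A^I(k)$. By Corollary \ref{cor:section}, the subset $D^\sigma=\PP^\sigma\setminus\{g=0\}$ is large in $\PP^\sigma$ for every $\sigma$.

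The formulas $s_i=\eta_iX_i^e/g$ define morphisms $D^\sigma\to\Delta^\sigma$ which are compatible with faces. Let $\psi_\sigma$ be the composite
\[
W\times D^\sigma\to W\times\Delta^\sigma\xrightarrow{\varphi_\sigma}Q.
\]
The source is large in $P\times\PP^\sigma$ by Lemma \ref{lem:closure}. By homotopy invariance, $\varphi_\sigma^*u$ is the pullback of $x_v$ from $W$, for any vertex $v\in\sigma$. The same is then true of $\psi_\sigma^*u$, so this class is numerically trivial. By Corollary \ref{cor:preimage}, there is a single $B\in\mathrm{Alt}(k)$ such that
\[
V^\sigma=\psi_\sigma^{-1}(Q\setminus\Pi_B)
\]
is large in $P\times\PP^\sigma$ for every $\sigma$.

\emph{Step 4: conclusion.}
Inclusions and projections give a commutative square of motivic spaces
\[
\begin{CD}
\colim_\sigma V^\sigma @>>> \colim_\sigma P\times\PP^\sigma\\
@V{\rho}VV @VVV\\
W\times K @>>> P\times K.
\end{CD}
\]
By Theorem \ref{thm:invisible}, both horizontal maps induce isomorphisms on $\MGL_J$-cohomology. The right vertical map has a section, given by the open immersions $\Delta^\sigma\to\PP^\sigma$, $(s_i)\mapsto[s_i]$. Hence $\rho^*$ is injective on $\MGL_J$-cohomology.

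The composite $f\rho$ is induced by the morphisms $\psi_\sigma|_{V^\sigma}$, so it factors through $Q\setminus\Pi_B$. Thus $\rho^*x=0$ by Lemma \ref{lem:family}, and $x$ maps to zero in $\MGL_J$-cohomology.
\end{proof}

\section{Isotropic cobordism}

\subsection{Main theorem and first reductions}

\begin{theorem}\label{thm:main}
Let $k$ be a flexible field, $J\subset\LL$ a nonzero invariant ideal, and $X$ a smooth projective variety over $k$.
\begin{enumerate}
\item The canonical map induces an isomorphism $\Omega^*_{\num}(X)\cong\MGL_J^{2*,*}(X)$. Every numerically trivial class is a pushforward from an anisotropic smooth projective variety.
\item $\MGL_J^{a,b}(X)=0$ for $a\ne2b$.
\end{enumerate}
\end{theorem}

By Lemma \ref{lem:easy}, the map $\Omega^*(X)\to\MGL_J^{2*,*}(X)$ is surjective, and its kernel consists of pushforwards from the anisotropic varieties $X\times A$. Such classes are numerically trivial. Conversely, numerically trivial classes lie in the kernel, by Theorem \ref{thm:vanishing} with $W=P=X$ and $K$ a point. This proves (1).

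Lemma \ref{lem:easy} also gives (2) for $a>2b$. For $a<2b$ a further argument is needed, because Theorem \ref{thm:vanishing} applies only to classes which come from $\MGL$.

\subsection{Lifting isotropic classes}

\begin{lemma}\label{lem:lifting}
Let $y\in\MGL_J^{a,b}(X)$. There exist a product of projective spaces $P$ and a large subset $V\subset P$ with the following property. If $\omega\in\Omega^{\dim P}(P)$ is the class of a rational point, then $(y\times\omega)|_{X\times V}$ lifts to $\MGL^{**}(X\times V)$.
\end{lemma}
\begin{proof}
By \eqref{eq:joins} and compactness, $y$ comes from a map
\[
\tilde y\colon\Sigma^\infty_+X\to\Sigma^{a,b}\MGL\otimes C_A^{\otimes n}
\]
for some anisotropic projective variety $A$ and some $n\ge1$. Embed $A$ in $\PP^N$ and put $U=\PP^N\setminus A$. This subset is large. Let $h=c_1(\OO(1))$, so that $h^N$ is the class of a rational point of $\PP^N$.

The class of the diagonal in $\Omega^*(\PP^N\times\PP^N)=\LL[h_1,h_2]/(h_1^{N+1},h_2^{N+1})$ is congruent to $h_2^N$ modulo $h_1$, as one sees by restricting to $\{\mathrm{pt}\}\times\PP^N$. The diagonal does not meet $A\times U$. So $h_2^N$ is divisible by $h_1$ in $\Omega^*(A\times U)$. Since $h_1^{N+1}=0$, the external power $(h^N)^{\times(N+1)}\in\Omega^*(U^{N+1})$ vanishes on $A\times U^{N+1}$. Viewed as a map out of $\Sigma^\infty_+U^{N+1}$, it therefore extends over $C_A\otimes\Sigma^\infty_+U^{N+1}$.

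Put $P=(\PP^N)^{n(N+1)}$ and $V=U^{n(N+1)}$, which is large by Lemma \ref{lem:closure}. The product of $n$ copies of our extension is a map
\[
\lambda\colon C_A^{\otimes n}\otimes\Sigma^\infty_+V\to\Sigma_T^{\dim P}\MGL
\]
which extends $\omega|_V$. Composing $\tilde y$ with $\lambda$ and the multiplication of $\MGL$, we obtain a class in $\MGL^{**}(X\times V)$. The map $\one\to C_A^{\otimes n}$ becomes an equivalence after tensoring with $\one_J$. Hence this class maps to $(y\times\omega)|_{X\times V}$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It remains to show that a class $y\in\MGL_J^{**}(X)$ of Chow degree $i>0$ is zero. Take $P$, $V$ and $\omega$ from Lemma \ref{lem:lifting}. The subset $W=X\times V$ is large in $X\times P$, and $(y\times\omega)|_W$ lifts to some $x\in\MGL^{2r-i,r}(W)$.

For every motivic spectrum $E$, the group $E^{2r-i,r}(W)$ is naturally the kernel of the restriction $E^{2r,r}(W\times S^i)\to E^{2r,r}(W)$ to the base point. So we may view $x$ as a class in $\Omega^r(W\times S^i)$. Since $S^i$ is connected, this class vanishes at every vertex of a triangulation. Theorem \ref{thm:vanishing} shows that $(y\times\omega)|_W=0$. Then $y\times\omega=0$ by Theorem \ref{thm:invisible}, and $y=0$ by the projective bundle formula.
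\end{proof}

\subsection{Isotropic motivic cohomology}
In this subsection $p$ is any prime and $J=I(p)$, the kernel of $\LL\xrightarrow{S}\LL[\bb]\to\F_p[\bb]$. A projective variety $A$ is then anisotropic if and only if all its closed points have degree divisible by $p$. Indeed, zero-cycles lift to $\Omega^*(A)$, and by \eqref{eq:RR} the Chern numbers of any $\deg x$ are degrees of zero-cycles on $A$. Isotropic motivic cohomology is the theory $H^{**}_{\iso}(-,\F_p)$ represented by $H\F_p\otimes\one_J$. We put
\[
R=\LL/I(p)=\F_p[a_i\mid i+1\text{ is not a power of }p].
\]

\begin{lemma}\label{lem:free}
For a projective variety $X$, the $R$-module $M=\Omega^*_{\num}(X)$ is free, and $M\otimes_R\F_p=\Ch^*_{\num}(X)$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:operations}, $S$ acts on $M[\bb]$ and on $R[\bb]$. Both actions are locally unipotent, hence invertible. So $x\otimes r\mapsto S(x)r$ is an isomorphism $M\otimes_{R,S}R[\bb]\cong M[\bb]$.

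The $p$-series of the formal group law over $R$ vanishes, so this law is strictly isomorphic to the additive one \cite[Appendix A2]{Rav}. Such an isomorphism gives a graded $R$-algebra map $\beta\colon R[\bb]\to R$ for which $\beta S$ is the composite $R\to\F_p\to R$. Put $\bar M=M\otimes_R\F_p$. Base change along $\beta$ gives an isomorphism of $R$-algebras
\[
\Phi\colon\bar M\otimes_{\F_p}R\cong M.
\]
In particular $M$ is free.

By \eqref{eq:RR}, we have $\deg(\Phi(x)\Phi(y)\beta(\td_X))=\deg(xy)\in\F_p$ for $x,y\in\bar M$. The classes $\Phi(y)\beta(\td_X)$ span $M$, and the pairing on $M$ has zero kernel. Hence so does the pairing on $\bar M$. By Corollary \ref{cor:basic}(2), $\bar M$ is a quotient of $\CH^*(X)/p$ compatibly with the pairings, so it is $\Ch^*_{\num}(X)$.
\end{proof}

\begin{corollary}\label{cor:motivic}
Let $k$ be a flexible field and $p$ a prime, possibly equal to $\operatorname{char}k$. There are classes $r_j\in H_{\iso}^{1-2p^j,1-p^j}(\Spec k,\F_p)$, for $j\ge0$, such that for every smooth projective $X$ there is an isomorphism of rings
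\[
H^{**}_{\iso}(X,\F_p)\cong\Ch^*_{\num}(X)\otimes\Lambda_{\F_p}(r_0,r_1,\dots).
\]
Every numerically trivial class in $\CH^*(X)/p$ is a pushforward from a smooth projective variety all of whose closed points have degree divisible by $p$.
\end{corollary}
\begin{proof}
Put $a_0=p$. Choose $\MGL$-linear maps $\MGL/a_i\to H\F_p$ extending the unit, and multiply them to obtain a map $\bigotimes_{i\ge0}\MGL/a_i\to H\F_p$, with the tensor product taken over $\MGL$. This is the only $\MGL$-linear map extending the unit, because $\pi_{2n+s,n}H\F_p=0$ for $n\ge0$ and $s\ge1$. It is therefore an equivalence by Theorem \ref{thm:HM}. Consequently
\[
H\F_p\otimes\one_J\simeq\bigotimes_{i\ge0}\MGL_J/a_i,
\]
where the tensor product is now over $\MGL_J$.

By Theorem \ref{thm:main}, $a_{p^j-1}$ is zero in $\pi_{**}\MGL_J=R$. So $\MGL_J/a_{p^j-1}$ is a free $\MGL_J$-module on $1$ and a class $r_j$ of the stated bidegree. By Theorem \ref{thm:main} and Lemma \ref{lem:free}, the remaining $a_i$ form a regular sequence on $\MGL_J^{**}(X)$, with quotient $\Ch^*_{\num}(X)$. It follows that $H^{**}_{\iso}(X,\F_p)$ is free over $\Ch^*_{\num}(X)$ on the products of distinct $r_j$.

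The $r_j$ have odd degree, so they anticommute. The square $r_j^2$ has Chow degree $2$, so it is a combination of products $r_ir_l$ with $i<l$ and $p^i+p^l=2p^j$. There are no such products, and hence $r_j^2=0$.

Finally, by Lemma \ref{lem:free}, a numerically trivial class in $\CH^*(X)/p$ has a numerically trivial lift to $\Omega^*(X)$. The last claim follows from Theorem \ref{thm:main}(1).
\end{proof}

\subsection{Isotropic modules and stable stems}
We return to an arbitrary nonzero invariant ideal $J$. Let $\mathcal N_J$ be the category of numerical motives with coefficients in $\LL/J$. It is the idempotent complete additive category generated by the Tate twists of projective varieties, with correspondences $\Omega^*_{\num}(X\times Y)$ as morphisms.

\begin{corollary}\label{cor:modules}
The thick subcategory of $\MGL_J$-modules generated by the $\Sigma_T^n\MGL_J\otimes\Sigma^\infty_+X$, for $X$ smooth projective and $n\in\Z$, is equivalent to $K^b(\mathcal N_J)$.
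\end{corollary}
\begin{proof}
By duality, the homotopy groups of the mapping spectra between the generators are groups $\MGL_J^{2c-i,c}(X\times Y)$. By Theorem \ref{thm:main}, these vanish for $i\ne0$ and are the morphism groups of $\mathcal N_J$ for $i=0$. So our category has a bounded weight structure with heart $\mathcal N_J$ \cite[Theorem 4.3.2]{Bon}. The weight complex functor to $K^b(\mathcal N_J)$ is exact and is the identity on the heart \cite{Sos}. Mapping spectra between objects of the heart are discrete on both sides, and the heart generates both categories. Hence the functor is an equivalence.
\end{proof}

In characteristic zero, the twists of smooth projective varieties generate $\SH(k)$ \cite{Rio}, so Corollary \ref{cor:modules} then describes all compact $\MGL_J$-modules.

\begin{corollary}\label{cor:stems}
Let $\one_J^\wedge=\operatorname{Tot}(\one_J\otimes\MGL^{\otimes\bullet+1})$ be the $\MGL$-nilpotent completion of the isotropic sphere, and view $J$ as an ideal of $\MU_*$. Then
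\[
\pi_{a,b}\one_J^\wedge\cong\Ext^{2b-a,\,2b}_{\MU_*\MU}(\MU_*,\MU_*/J).
\]
\end{corollary}
\begin{proof}
The cosimplicial ring $\pi_{2*,*}\MGL^{\otimes\bullet+1}$ is $\pi_{2*}\MU^{\otimes\bullet+1}$, by \cite[\S6]{NSO} and Corollary \ref{cor:basic}(2). Each $\MGL^{\otimes s+1}$ is a sum of modules $\Sigma_T^n\MGL$. By Theorem \ref{thm:main}, $\pi_{**}(\one_J\otimes\MGL^{\otimes\bullet+1})$ is therefore the quotient of this cosimplicial ring by $J$, and it is concentrated in Chow degree zero. The quotient is the cobar construction on the comodule $\MU_*/J$. For each $b$, the maps from $T^b$ thus form a cosimplicial discrete spectrum. The homotopy group in degree $-s$ of its totalization is the $s$-th cohomology group of the cobar complex in internal degree $2b$.
\end{proof}

For $J=I(p)$ with $p$ odd, change of rings identifies these groups with the cohomology of the algebra of reduced Steenrod powers. For $J=I(2)$ one obtains the cohomology of the mod $2$ Steenrod algebra with doubled grading, in agreement with \cite{Tan21}.

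\end{document}
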